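# Real Analytic Haefliger Structures and their Godbillon–Vey Map

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Godbillon–Vey map from the classifying space of real analytic, transversely oriented Haefliger structures of codimension one to $K(\mathbb R,3)$ is not a homology equivalence. It fails to be one rationally, in some degree at most $6$. The corresponding map for the group of analytic circle diffeomorphisms is not a homology equivalence either. The obstruction is a five-linear cocycle on infinitesimal deformations, built from the Wronskian of vector fields. A Sard theorem for composition equations between analytic functions turns it into an obstruction for the homology of the discrete groups.

## Introduction

Our purpose is to show that the Godbillon–Vey class does not account for the homology of real analytic foliations of codimension one. Let $B\overline\Gamma_1^\omega$ be the classifying space for transversely oriented analytic Haefliger structures of codimension one. Haefliger [6] proved that it is the Eilenberg–MacLane space of a perfect group $\Gamma_H$. The Godbillon–Vey class defines a map
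$$gv:\ B\overline\Gamma_1^\omega\longrightarrow K(\mathbb R,3),$$
where $\mathbb R$ is discrete. The rational homology of the target is $\Lambda^k_{\mathbb Q}\mathbb R$ in degree $3k$ and zero in the other degrees. The maps induced in degrees $6,9,\dots$ are Morita's discontinuous invariants [13], [14].

Thurston [19] showed that $gv_*$ is onto in degree $3$; for the analytic construction see Brooks' appendix to [2]. Kitano, Mitsumatsu and Morita [9] recently proved that this surjection splits, and that it is injective on the subgroup generated by Thurston's cycles. These results leave open whether $gv$ is a homology equivalence. This is the analytic form of the old question whether the smooth Haefliger space is a $K(\mathbb R,3)$. There is a parallel homomorphism for flat circle bundles, and determining its kernel and cokernel is posed as a problem in [8], in both categories. To our knowledge, neither analytic homomorphism was known to differ from an isomorphism.

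Our main result (Theorem 8) answers the question negatively:
$$gv_*:\ H_k(B\overline\Gamma_1^\omega;\mathbb Q)\longrightarrow H_k(K(\mathbb R,3);\mathbb Q)\quad\text{is not bijective for some }k\le 6 .$$
Moreover, either $gv_*$ has a kernel in degree at most $5$, or $H_6$ cannot be spanned by countably many finite-dimensional families of cycles. It follows that the plus construction $B\Gamma_H^+$ has a nonzero rational homotopy class, of degree at most $6$, which is invisible to $gv$ (Corollary 9). The homomorphism for analytic circle bundles is not an isomorphism either (Theorem 10). The proof does not single out the degree, and it does not decide the smooth question.

The argument has the shape of Mumford's theorem on zero-cycles ([15], see also [1]), where a nonzero differential form prevents a group of cycles from being small. Our form is of the kind used for characteristic classes of families of foliations (cf. [5]). It comes from the invariant expression
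$$\operatorname{Wr}(X_1,X_2,X_3,X_4)\,X_5\,dx$$
in five vector fields. We have no family of cycles on which to evaluate it, so we use a chain: a five-dimensional cube times a circle, which can be bent in five directions. If $gv$ were a homology equivalence, the facets of this chain could be capped off, each cap staying fixed under one of the bendings, and the resulting cycle would bound. Differentiating the bounding chain in the five directions would contradict Stokes' formula. Nothing makes a bounding chain depend differentiably on its boundary, however, and the main work is to obtain approximate derivatives from existence alone.

In Section 1 we write down the cocycles and show that the Wronskian form has large rank. Section 2 introduces the cube, its bendings, and a Gaussian measure that they nearly preserve. In Section 3 we prove the Sard theorem which supplies the approximate derivatives. Section 4 contains the homological conclusions. Appendix A justifies our simplicial model of $B\overline\Gamma_1^\omega$, and Appendix B derives the required property of the measure from Ramer's formula.

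## 1. The Godbillon–Vey cocycle and the Wronskian cocycle

Let $I=[-1,1]$. A *chart* is a real function $h$, analytic near $I$, with $h'>0$ on $I$. Let $M$ be the monoid consisting of the identity and the charts $u$ with $u(I)\subset(-1,1)$. Its nerve $NM$ is a model for $B\overline\Gamma_1^\omega$ (Appendix A).

A $p$-simplex of $NM$ is a family $u_{ij}\in M$, $0\le i<j\le p$, with $u_{ij}\circ u_{jk}=u_{ik}$. We write it as $[h_0,\dots,h_p]$, where the $h_i$ are charts and $u_{ij}=h_i^{-1}\circ h_j$. The intervals $h_i(I)$ decrease, and the presentation is unique up to an analytic change of coordinate on $h_0(I)$. Chains will be unnormalized, with rational coefficients. A *complex* will mean a semi-simplicial set.

Let $W\to NM$ be a map from a complex, and let $u_e\in M$ be the image of an edge $e$. A $p$-cochain on $W$ with values in functions, $1$-forms or vector fields assigns to a simplex with image $[h_0,\dots,h_p]$ a smooth object of that type on $h_p(I)$, compatibly with changes of coordinate. Coboundaries and cup products are given by the usual formulas, followed by restriction to the last interval. For $W$ finite, $\|\cdot\|$ denotes the maximum over the simplices of the $C^3(I)$-norm of the pullback by $h_p$.

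Put $x_i=h_i(0)$. As in [3, §4], we turn a $p$-cochain $\phi$ of $1$-forms into a real $(p+1)$-cochain by coupling it with the period cocycle:
$$(\Psi\phi)[h_0,\dots,h_{p+1}]=\int_{x_p}^{x_{p+1}}\phi[h_0,\dots,h_p]. \tag{1.1}$$
With $\ell_i=\log (h_i^{-1})'$, the formula $\ell[h_0,h_1]=\ell_1-\ell_0$ defines a $1$-cocycle of functions. Up to a nonzero constant, the Godbillon–Vey class is represented by the Bott–Thurston cocycle ([2], [4])
$$\mathrm{gv}=\Psi(\ell\cup d\ell).\tag{1.2}$$

For vector fields $X_j=X_j(x)\,\partial_x$, set
$$\lambda(X_1,\dots,X_5)=\det\big(X_j^{(k)}\big)_{1\le j\le4,\ 0\le k\le 3}\;X_5\,dx .$$
Five $1$-cochains $\xi_1,\dots,\xi_5$ of vector fields then give a real $6$-cochain
$$\Omega=\Omega_{\xi_1,\dots,\xi_5}=\Psi\,\lambda(\xi_1\cup\dots\cup\xi_5).\tag{1.3}$$

**Lemma 1.** *$1^0$. The map $\Psi$ commutes with the coboundary $\delta$, and $\lambda$ commutes with changes of coordinate.*

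*$2^0$. If $W$ is finite, $\sigma$ is a $6$-simplex and $c$ is a $7$-chain, then*
$$|\Omega(\sigma)|\le C\prod_i\big\|\xi_i|_\sigma\big\|,\qquad |\Omega(\partial c)|\le C\sum_i\|\delta\xi_i\|\prod_{j\ne i}\|\xi_j\| .$$
*The constant depends only on $c$ and on bounds for $\|u_e\|_{C^4}$ and $1/u_e'$.*

*Proof.* $1^0$. The last two terms of $(\delta\Psi\phi)[h_0,\dots,h_{p+2}]$ add up to $(-1)^{p+1}\int_{x_{p+1}}^{x_{p+2}}\phi[h_0,\dots,h_p]$. This is the last term of $\Psi\delta\phi$, and the other terms agree.

The pullback of $X$ by $h$ is $(X\circ h)/h'$. Composing four functions with $h$ multiplies their Wronskian by $h'^6$, and dividing them by $h'$ multiplies it by $h'^{-4}$. The factor $X_5$ contributes $h'^{-1}$. Hence $\lambda$ transforms as a $1$-form.

$2^0$. The first bound holds because $\lambda$ involves at most three derivatives of each argument. The second follows in the same way from $1^0$ and the Leibniz rule. ∎

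We shall need to know that $\int_0^1\lambda$ stays large on subspaces of small codimension. Take
$$(a_1,\dots,a_5)=(1,3,9,27,40).$$
No nonempty proper subfamily of these numbers has a vanishing signed sum. For the whole family, the only such sums are $\pm(a_1+a_2+a_3+a_4-a_5)$.

Choose positive integers $k_1<k_2<\cdots$ such that $\sum_i\pm a_ik_{j_i}=0$ forces $j_1=\dots=j_5$. A relation in which the largest index $j$ occupies some but not all of the five places determines $k_j$ from the earlier terms. Thus only $O(j^4)$ values are forbidden at step $j$, and we can arrange that $k_j=O(j^5)$. For $s\in\mathbb R^m$ put
$$Y^i_s(x)=\sum_{j=1}^m s_j\,k_j^{-6/5}\cos(2\pi a_ik_jx).\tag{1.4}$$

**Lemma 2.** *There is a constant $c_0\neq0$ with the following property. If $m\to\infty$ and $V_1,\dots,V_5\subset\mathbb R^m$ have codimension $o(m)$, then there are $s_i\in V_i$ with $|s_i|\le1$ and*
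$$\int_0^1\lambda(Y^1_{s_1},\dots,Y^5_{s_5})=c_0+o(1).$$

*Proof.* Expand the cosines in exponentials. The Wronskian of four exponentials is their product times a Vandermonde determinant of degree $6$. By the choice of the $k_j$, the integral equals
$$c_0\sum_j s_{1j}s_{2j}\cdots s_{5j},\qquad c_0=-2^{-4}(2\pi)^6\prod_{k<l\le4}(a_l-a_k).$$
This form is bounded by $|c_0|\prod|s_i|$, whatever $m$ is.

For the standard basis $\mathbf e_j$ one has $\sum_j\operatorname{dist}(\mathbf e_j,V_i)^2=\operatorname{codim}V_i$. So some $\mathbf e_j$ is at distance $o(1)$ from all five subspaces. Take for $s_i$ its orthogonal projection to $V_i$. ∎

## 2. Cubes of charts and their bendings

A *labelled $p$-simplex* is a pair $\tau=(\sigma,b)$, where $\sigma$ is a $p$-simplex of $NM$ and $b$ is a real $2$-cochain on the standard $p$-simplex with $\delta b=\sigma^*\mathrm{gv}$. The labelled simplices form a complex $F$ over $NM$. In this section we construct a family of maps from $[0,1]^5\times S^1$ to $F$.

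Order $\frac12\mathbb Z$ by declaring each integer smaller than its two neighbours. Let $\widetilde Q$ be the order complex of the poset $\{0,1\}^5\times\frac12\mathbb Z$, and put $Q=\widetilde Q/\mathbb Z$. This triangulates $[0,1]^5\times S^1$. We also write $Q$ for its fundamental chain, so that
$$\partial Q=\partial_1Q+\dots+\partial_5Q,$$
where $\partial_iQ$ is carried by the two facets $\varepsilon_i=0$ and $\varepsilon_i=1$.

Let $|v|\in\{0,\dots,6\}$ be the rank of a vertex $v=(\varepsilon_1,\dots,\varepsilon_5,\theta)$ in the poset. The reference charts
$$h^0_v(x)=\theta+(7-|v|)\,x$$
have strictly nested images along every simplex.

A *configuration* is a pair $\omega=(h,z)$. Here $h$ is a family of charts $h_v$ close to the $h_v^0$, with $h_{v+1}=h_v+1$, and $z$ is a real $1$-cochain on $Q$. The charts define a map $Q\to NM$. On $Q$ the cocycle $\mathrm{gv}$ has the primitive
$$b_0[h_0,h_1,h_2]=\int_{x_1}^{x_2}\ell_0\,d(\ell_1-\ell_0),$$
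by the computation in Lemma 1. The labels $b=b_0+\delta z$ therefore lift this map to $F$. We write $Q_\omega$ and $\partial_iQ_\omega$ for the image chains, in $F$ or in $NM$.

Let $g$ be an analytic diffeomorphism of $\mathbb R$, close to the identity and commuting with $x\mapsto x+1$. Replacing $h_j$ by $g\circ h_j$ replaces $\ell_j$, read in the old coordinate, by $\ell_j-\log g'$. Hence
$$b_0(g\circ h)=b_0(h)-\delta\gamma_g,\qquad \gamma_g[h_0,h_1]=\int_{x_0}^{x_1}\log g'\;d\ell_0 .\tag{2.1}$$
The *bending* $T^i_g$ acts on configurations by changing the data on the facet $\varepsilon_i=1$ only. It replaces $h_v$ by $g\circ h_v$ at the vertices of this facet, and adds $\gamma_g$ to $z$ on its edges.

The infinitesimal bending by a $1$-periodic vector field $X$ is the cocycle $X\delta\varepsilon_i$. It equals $X$ on the edges along which $\varepsilon_i$ increases, and $0$ on the others.

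**Lemma 3.** *$1^0$. The bending $T^i_g$ does not change the restriction of $Q\to F$ to either of the facets $\varepsilon_i=0$, $\varepsilon_i=1$.*

*$2^0$. For every configuration, and for $\xi_i=X_i\delta\varepsilon_i$, one has $\Omega(Q)=\pm\int_0^1\lambda(X_1,\dots,X_5)$.*

*Proof.* $1^0$. The simplices of $NM$ are unchanged, and so are the labels, by (2.1).

$2^0$. A simplex $v_0<\dots<v_6$ contributes only if its $i$-th step raises $\varepsilon_i$ for $i=1,\dots,5$. There are two such simplices. Their last steps go from $\theta=0$ to $\theta=\pm\frac12$, and their orientations are opposite. The two integrals (1.1) combine into an integral over one period. ∎

The five bendings do not commute, and we shall need configurations that are generic for all of them at once. To find them we use a Gaussian measure in the coordinate $\log h'$, a device due to Shavgulidze [18].

Let $\mathcal A^r$ be the Hilbert space of real power series $\sum y_k(x/2)^k$ with $\sum(1+k)^{2r}y_k^2<\infty$. Give the chart $h_v$ the coordinates
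$$\big(h_v(0)-h_v^0(0),\ \log h_v'-\log (h_v^0)'\big).$$
Since $Q$ has $64$ vertices, we set
$$\mathcal B=(\mathbb R\times\mathcal A^1)^{64}\times C^1(Q;\mathbb R),\qquad \mathcal H=(\mathbb R\times\mathcal A^2)^{64}\times C^1(Q;\mathbb R).$$
The inclusion $\mathcal H\subset\mathcal B$ is Hilbert–Schmidt with dense image. Thus $\mathcal B$ carries a centred Gaussian measure $\mu$, of full support, with Cameron–Martin space $\mathcal H$.

Fix a small open ball $U$ about $0\in\mathcal B$, all of whose points are configurations, and let $U_0=\frac12U$.

**Lemma 4.** *Let $g$ tend to the identity uniformly, as a holomorphic function on the strip $|\operatorname{Im}x|\le30$. Then eventually $(T^i_g)^{-1}U_0\subset U$, and*
$$\mu(\mathcal N)\le2\,\mu\big((T^i_g)^{-1}\mathcal N\big)+o(1)$$
*uniformly over the Borel sets $\mathcal N\subset U_0$.*

The proof is in Appendix B.

## 3. A Sard theorem for composition equations

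Sard's theorem fails for polynomial maps on Hilbert space (Kupka [10]). It can be recovered on sets that are well approximated by finite-dimensional spaces, by Yomdin's method of polynomial approximation and Bézout bounds ([20], [11]). We use that method in a form which permits a small corank, and which applies at every approximate solution of a system.

Let $P:\mathbb R^m\times\mathbb R^n\to\mathbb R^{n'}$ be a polynomial map of degree at most $d$, with $d\ge1$. At a point $(t,w)$, the cost of lifting a tangent vector $s\in\mathbb R^m$ is the quadratic form
$$q_{t,w}(s)=\min_{\dot w\in\mathbb R^n}\Big(|s|^2+|\dot w|^2+|DP_{(t,w)}(s,\dot w)|^2\Big).\tag{3.1}$$

**Lemma 5.** *Let $R\ge1$ and $\Theta>0$. Let $\Sigma$ be the set of $t\in(-1,1)^m$ for which there exists $w$ with*
$$|w|<R,\qquad |P(t,w)|<1,\qquad \det q_{t,w}>\Theta^2 .$$
*Then, with $D=2d(m+n+2)$,*
$$\operatorname{vol}\Sigma\le\Theta^{-1}\big(2R(m+n+n')\big)^m D^{m+n}.$$

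*Proof.* By the Schur complement formula, $\det q=A/A_0$, where
$$A=\det(1+DP^{\mathsf T}DP),\qquad A_0=\det(1+D_wP^{\mathsf T}D_wP).$$
The polynomial
$$f=(R^2-|w|^2)(1-|P|^2)(A-\Theta^2A_0)$$
has degree at most $D$. Let $O\subset(-1,1)^m\times\mathbb R^n$ be the open set where all three factors are positive.

For $t\in\Sigma$ the fibre $O_t$ is nonempty and bounded, and $f$ vanishes on its boundary. For any $\zeta\in\mathbb R^n$, the function $fe^{-\langle\zeta,w\rangle}$ therefore has a maximum in $O_t$. At that point $\nabla_w\log f=\zeta$. By the theorems of Sard and Fubini, we can fix $\zeta$ which is a regular value of $\nabla_w\log f$ on $O_t$ for almost every $t$.

Let $Y\subset O$ be the set of solutions of $\nabla_w\log f=\zeta$ that are nondegenerate in $w$. It is an $m$-manifold. Its projection to $t$ is a local diffeomorphism, whose image contains almost all of $\Sigma$. Embed $Y$ in $\mathbb R^{m+n+n'}$ by $(t,w,P)$. In the local coordinate $t$ the induced metric dominates $q$, so that
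$$\operatorname{vol}Y\ge\Theta\operatorname{vol}\Sigma .$$

On the other hand, the volume element of $Y$ is at most the sum of the absolute Jacobians of its projections to the coordinate $m$-planes. There are at most $(m+n+n')^m$ projections, each with image in a cube of side $2R$. A point of a fibre at which the Jacobian is nonzero is a nondegenerate solution of $m+n$ polynomial equations of degree at most $D$. These are $\nabla_wf=\zeta f$ and the $m$ equations of the fibre. By Bézout's theorem there are at most $D^{m+n}$ such points. The area formula gives the result. ∎

We now pass to analytic equations.

**Definition.** A *bounded family* over a Borel set $E\subset U_0$ consists of a finite complex $W$, a map $Q\to W$, and maps $u^\omega:W\to NM$ for $\omega\in E$, such that:

- $u^\omega$ is Borel in $\omega$, and induces on $Q$ the map defined by $\omega$;
- the $u_e^\omega$ are holomorphic and uniformly bounded on a fixed complex neighbourhood of $I$, and $1/(u_e^\omega)'$ is uniformly bounded on $I$.

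A set $W_i$ of edges is *frozen in direction $i$* if there is a constant $C$ with the following property. For every $\omega\in U$ and $0<\epsilon\le\frac12$, the tuples $(u^{\omega'}_e)_{e\in W_i}$, where $\omega'$ ranges over the points $T^i_g\omega$ lying in $E$, can be covered by $\epsilon^{-C}$ balls of radius $\epsilon$ in the uniform norm on $I$.

For a large integer $L$ we put
$$m=\lfloor\log^3L\rfloor,\qquad \kappa=e^{-\sqrt L}.$$

**Proposition 6.** *Consider a bounded family over $E$, and let $W_i$ be frozen in direction $i$. There are Borel sets $\mathcal N_L\subset E$, with $\mu(\mathcal N_L)\to0$, such that at each point of $E\setminus\mathcal N_L$ there is a subspace $V\subset\mathbb R^m$ of codimension at most $10\log^2L$ with the following property.*

*For every $s\in V$ with $|s|\le1$, there are a $1$-periodic vector field $X$ and a $1$-cochain $\xi$ of vector fields on $W$ satisfying*
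$$\|X-\kappa Y^i_s\|_{C^3}\le\kappa^{3/2},\qquad\|\xi\|\le e^{L/9},\tag{3.2}$$
$$\|\delta\xi\|,\quad\big\|\xi|_{W_i}\big\|,\quad\big\|\xi|_Q-X\delta\varepsilon_i\big\|\ \le\ e^{-8L/9}.\tag{3.3}$$

*Proof.* By Lemma 3 we may add to $W_i$ the edges of the two facets $\varepsilon_i=0,1$. For $t\in(-1,1)^m$ let
$$g_t=\mathrm{id}+\kappa Y^i_t,\qquad T_t=T^i_{g_t}.$$
Since $k_m=O(\log^{15}L)$, the maps $g_t$ tend to the identity on the strip of Lemma 4, uniformly in $t$. Fix $\omega=(h,z)\in U$. All constants below are independent of $\omega$, $t$ and $L$.

*The polynomial system.* Denote by $\bar f$ the Chebyshev expansion of $f$ on $I$, truncated in degree $\nu=\lceil C_1L\rceil$. The functions $u_e$, $h_v$ and $Y^i_t\circ h_v$ are holomorphic and of size $e^{o(L)}$ on a fixed ellipse about $I$. We may therefore choose $C_1$ so that each of them satisfies
$$\|f-\bar f\|_{C^5}\le e^{-3L}\tag{3.4}$$
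on a fixed interval containing $I$ in its interior.

Introduce an unknown polynomial $p_e$ of degree at most $\nu$ for each edge of $W$. Let $w\in\mathbb R^n$ be the vector of all their Chebyshev coefficients. Consider the following polynomials in $x$:
$$
\begin{array}{ll}
p_{01}\circ p_{12}-p_{02}, &\text{for each 2-simplex of }W,\\[2pt]
\bar h_v\circ p_e-\bar h_{v'}-\kappa\,\overline{Y^i_t\circ h_{v'}}, &\text{for each edge }e=(v,v')\text{ of }Q\text{ along which }\varepsilon_i\text{ increases},\\[2pt]
p_e-c_e, &\text{for each }e\in W_i .
\end{array}\tag{3.5}
$$
In the second line we use a fixed lift of $e$ to $\widetilde Q$. To define the $c_e$, cover the frozen tuples by $e^{O(L)}$ balls of radius $e^{-2L}$, choose one tuple in each ball, and truncate it. This gives $e^{O(L)}$ choices of $(c_e)$.

For each choice, let $P(t,w)$ be $e^L$ times the vector of Chebyshev coefficients of (3.5). Then
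$$n=O(L),\qquad n'=O(L^2),\qquad d=O(L).$$
The derivative $DP$, and hence $q$, does not depend on the choice.

Suppose that $T_t\omega\in E$, and let $u_e$ be the maps of the family at that point. They satisfy the exact equations
$$u_{01}\circ u_{12}=u_{02},\qquad h_v\circ u_e=g_t\circ h_{v'}.$$
Put $p_e=\bar u_e$. Then $|w|<R$ for a constant $R$. By (3.4), for one of the choices of $(c_e)$ all the expressions (3.5) are $O(e^{-2L})$ on $I$, so that $|P(t,w)|<1$. Write $q(\omega,t)$ for the form (3.1) at this point. It is a Borel function of $(\omega,t)$.

*The exceptional set.* Apply Lemma 5 to each choice, with $\Theta=\exp(L\log^2L)$. For large $L$ we obtain
$$\operatorname{vol}\{t:\ T_t\omega\in E,\ \det q(\omega,t)>\Theta^2\}\le\Theta^{-1}e^{O(L\log L)}\le e^{-L}.$$
By Fubini's theorem there is a value of $t$ for which the set
$$\{\omega\in U:\ T_t\omega\in E,\ \det q(\omega,t)>\Theta^2\}$$
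has $\mu$-measure at most $e^{-L}$. Fix this $t$, and let $\mathcal N_L$ be the image of that set under $T_t$. Lemma 4 gives $\mu(\mathcal N_L)\to0$.

*The cochain.* Every point of $E\setminus\mathcal N_L$ is of the form $T_t\omega$, with $\omega\in U$ and $\det q(\omega,t)\le\Theta^2$. All eigenvalues of $q$ are at least $1$, so at most $10\log^2L$ of them exceed $e^{L/5}$. Let $V$ be the sum of the remaining eigenspaces.

For $s\in V$ with $|s|\le1$, there is a vector $\dot w$ with
$$|\dot w|\le e^{L/10},\qquad |DP(s,\dot w)|\le e^{L/10}.$$
Let $\dot p_e$ be the corresponding polynomials. By Markov's inequality, their $C^4$-norms are at most $L^{O(1)}e^{L/10}$, on $I$ and on its $\nu^{-2}$-neighbourhood. For the same reason, the derivatives of (3.5) in the direction $(s,\dot w)$ have $C^3(I)$-norm at most $L^{O(1)}e^{-9L/10}$.

By (3.4), this last bound persists when the truncations are replaced by the exact functions. It therefore holds for
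$$\dot p_{01}\circ u_{12}+(u_{01}'\circ u_{12})\,\dot p_{12}-\dot p_{02},\qquad (h_v'\circ u_e)\,\dot p_e-\kappa Y^i_s\circ h_{v'},\qquad \dot p_e\ \ (e\in W_i).\tag{3.6}$$

Define $\xi(e)=\dot p_e/u_e'$, as a vector field on $I$ in the chart of the last vertex of $e$, and put $X=\kappa Y^i_s\circ g_t^{-1}$. Dividing the first expression in (3.6) by $u_{02}'$ gives $\delta\xi$. Dividing the second by $(h_v\circ u_e)'=(g_t\circ h_{v'})'$ gives $\xi(e)-(g_t\circ h_{v'})^*X$, and $g_t\circ h_{v'}$ is the chart of $T_t\omega$ at $v'$. The remaining edges of $Q$ lie in $W_i$. This proves (3.3) and the bound on $\|\xi\|$.

Finally, $\|X-\kappa Y^i_s\|_{C^3}\le\kappa^2m^{O(1)}\le\kappa^{3/2}$. ∎

**Remark 1.** No continuity of $u^\omega$ in $\omega$ was used. Analyticity enters through the fact that $O(L)$ unknowns suffice for precision $e^{-L}$. For smooth functions there is no such bound, and the proof does not apply.

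## 4. The Godbillon–Vey map on homology

We first explain how chains are chosen measurably. With the $C^\infty$ topology, $M$ is $\sigma$-compact. Indeed, by Montel's theorem the following set $M_C$ is compact: the identity, together with those $u$ that are holomorphic and bounded by $C$ on the $1/C$-neighbourhood of $I$ and satisfy $u'\ge1/C$ and $|u|\le1-1/C$ on $I$.

A family of chains is *Borel* if its parameter space splits into countably many Borel pieces, on each of which it has the form $\sum r_k\sigma_k$ with fixed $r_k\in\mathbb Q$ and Borel maps $\sigma_k$. For fixed $r_k$, an identity between chains is a finite union of closed conditions, one for each pattern of coincidences that implies it. We use the Arsenin–Kunugui theorem [7, Theorem 18.18]: a Borel relation between Polish spaces with $\sigma$-compact sections has a Borel projection and a Borel uniformization. It shows that a Borel family of boundaries is the boundary of a Borel family. One may also impose any satisfiable side condition that is a countable union of closed conditions.

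A *finite-dimensional family of cycles* is a set of cycles $\sum_{k=1}^Nr_k\sigma_k$, with fixed coefficients, whose tuples of edge maps form a set of finite upper box dimension in the uniform norm. Families parametrized by Hölder maps from a finite-dimensional cube are examples.

**Proposition 7.** *There are no Borel families $A_1,\dots,A_5,Z$ of $6$-chains of $NM$, parametrized by $U$, such that:*

*$1^0$. $A_i(T^i_g\omega)=A_i(\omega)$ whenever both points lie in $U$;*

*$2^0$. $Z$ takes its values in a countable union of compact finite-dimensional families of cycles;*

*$3^0$. $Q_\omega-\sum_iA_i(\omega)-Z(\omega)$ is a boundary for every $\omega\in U$.*

*Proof.* Suppose they exist. Choose a Borel family of $7$-chains $c$ with
$$Q=\sum_iA_i+Z+\partial c.\tag{4.1}$$
The simplices occurring in (4.1) generate a finite subcomplex of $NM$. This subcomplex, together with the map from $Q$ and the chains in (4.1), has only countably many possible isomorphism types.

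There is therefore a Borel set $E\subset U_0$ with $\mu(E)>0$ on which the type is constant, all edge maps lie in one $M_C$, and $Z$ lies in one finite-dimensional family. We obtain a bounded family over $E$, and (4.1) holds as an identity between fixed chains of $W$.

Let $W_i$ consist of the edges of the simplices in the supports of $A_i$ and $Z$. Along the bendings of a given $\omega$ in direction $i$, the chain $A_i$ is constant. Its tuple of edge maps thus takes a bounded number of values. Together with $2^0$, this shows that $W_i$ is frozen in direction $i$.

For large $L$, choose a point of $E$ outside the five exceptional sets of Proposition 6. The resulting subspaces $V_1,\dots,V_5$ have codimension at most $10\log^2L=o(m)$. Choose $s_i\in V_i$ by Lemma 2, and let $X_i$ and $\xi_i$ be the corresponding fields and cochains. We evaluate $\Omega=\Omega_{\xi_1,\dots,\xi_5}$ on both sides of (4.1).

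On the right-hand side we use Lemma 1. Each term of the estimate has one factor at most $e^{-8L/9}$ and four factors at most $e^{L/9}$. Hence
$$\Omega(Q)=O(e^{-4L/9}).$$
On the left-hand side, replacing the $\xi_i$ by $X_i\delta\varepsilon_i$ causes an error of the same order. Lemma 3, (3.2) and Lemma 2 then give
$$\Omega(Q)=\pm\int_0^1\lambda(X_1,\dots,X_5)+O(e^{-4L/9})=\pm\,e^{-5\sqrt L}\,(c_0+o(1)).$$
Here we used $\|Y^i_s\|_{C^3}\le m^{O(1)}$. The two estimates are incompatible as $L\to\infty$. ∎

We can now prove the main result.

**Theorem 8.** *The map $gv_*:H_k(B\overline\Gamma_1^\omega;\mathbb Q)\to H_k(K(\mathbb R,3);\mathbb Q)$ is not bijective for some $k\le6$. More precisely, if it is injective for all $k\le5$, then:*

*$1^0$. $H_6(B\overline\Gamma_1^\omega;\mathbb Q)$ is not spanned by countably many finite-dimensional families of cycles;*

*$2^0$. Morita's invariant $gv_*:H_6(B\overline\Gamma_1^\omega;\mathbb Q)\to\Lambda^2_{\mathbb Q}\mathbb R$ is not bijective.*

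*Proof.* Assume injectivity for $k\le5$. The rational homology of $NM$ then vanishes in degrees $1,2,4,5$. By Thurston's theorem ([19], [2]), $\mathrm{gv}$ identifies the third homology with $\mathbb R$.

We assign to each labelled $p$-simplex $\tau=(\sigma,b)$, $1\le p\le5$, a $(p+1)$-chain $S\tau$ of $NM$, Borel in $\tau$, such that
$$\partial S\tau=\sigma-S\partial\tau .\tag{4.2}$$
We put $S=0$ in degree $0$ and extend linearly. By induction, the right-hand side of (4.2) is a cycle. For $p=1,2$ it bounds. For $p=2$ we add a $3$-cycle to $S\tau$ so that
$$\mathrm{gv}(S\tau)=b(\tau).$$
For $p=3$ the right-hand side then has Godbillon–Vey number $\mathrm{gv}(\sigma)-b(\partial\tau)=0$, so it bounds. For $p=4,5$ it bounds because the homology vanishes.

Set $A_i(\omega)=S(\partial_iQ_\omega)$. By Lemma 3 it is invariant under the bendings $T^i_g$. By (4.2),
$$Q_\omega-\sum_iA_i(\omega)=Q_\omega-S\partial Q_\omega\tag{4.3}$$
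is a cycle of $NM$.

$1^0$. Suppose that countably many finite-dimensional families span $H_6$. Intersect them with the sets $M_C$, take closures, and form rational linear combinations. This produces countably many compact finite-dimensional families of cycles which together meet every homology class. We can select from them a Borel family $Z$ homologous to (4.3). This contradicts Proposition 7.

$2^0$. Consider the cup product $\beta=\mathrm{gv}\wedge\mathrm{gv}$, a $6$-cocycle with values in $\Lambda^2_{\mathbb Q}\mathbb R$. Up to a factor $2$, evaluation of $\beta$ is Morita's invariant. On $F$ we have $\beta=\delta(b\wedge\mathrm{gv})$.

Suppose the invariant is bijective. By surjectivity, we can require in degree $p=5$ that
$$\beta(S\tau)=(b\wedge\mathrm{gv})(\tau).$$
This is an admissible side condition for a Borel choice, because an identity in $\Lambda^2_{\mathbb Q}\mathbb R$ follows from finitely many rational linear relations among the numbers involved. Now $\beta$ vanishes on the cycle (4.3). By injectivity that cycle bounds, which contradicts Proposition 7 with $Z=0$. ∎

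**Corollary 9.** *For some $k$ with $2\le k\le6$, the homomorphism $\pi_k(B\Gamma_H^+)\otimes\mathbb Q\to\pi_k(K(\mathbb R,3))$ induced by $gv$ has a nonzero kernel.*

*Proof.* Otherwise $\pi_2\otimes\mathbb Q=0$. The rational Hurewicz theorem and Thurston's theorem then show that the map is onto on $\pi_3\otimes\mathbb Q$. So it is bijective on rational homotopy through degree $6$, and onto in degree $7$. It is therefore bijective on rational homology through degree $6$, contrary to Theorem 8. ∎

**Remark 2.** By Theorem 8, the following two statements cannot both hold: the smooth Godbillon–Vey map $B\overline\Gamma_1^\infty\to K(\mathbb R,3)$ is a homotopy equivalence; the map $B\overline\Gamma_1^\omega\to B\overline\Gamma_1^\infty$ is a homology equivalence.

We conclude with the circle. Let $G=\widetilde{\mathrm{Diff}}{}^\omega_+(S^1)$ be the discrete group of analytic diffeomorphisms of $\mathbb R$ commuting with $x\mapsto x+1$. A simplex of its nerve is again written $[h_0,\dots,h_p]$, now with $h_i\in G$. Cochains take their values in $1$-periodic functions, forms or vector fields. Besides (1.2), there is the Bott–Thurston $2$-cocycle $\alpha=\int_0^1\ell\cup d\ell$. Together they define
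$$\Phi=(\alpha,\mathrm{gv}):\ BG\longrightarrow K(\mathbb R,2)\times K(\mathbb R,3).$$
Proposition 7 holds for $5$-chains of $G$. Its proof needs the following four changes.

(i) In (1.3), $\Psi$ is replaced by $\int_0^1$, and $Q$ is the order complex of $\{0,1\}^5$, with $h_v^0=\mathrm{id}$. In Lemma 3, exactly one simplex now contributes to $\Omega(Q)$.

(ii) A labelled simplex also carries a primitive of $\alpha$. On $Q$ we take $\int_0^1\ell_0\,d(\ell_1-\ell_0)+\delta z'$, where the real $0$-cochain $z'$ is a further coordinate of the configuration. The bending adds $\int_0^1\log g'\,d\ell_v$ to $z'(v)$ at the vertices it moves. As in (2.1), this keeps the labels on both facets unchanged.

(iii) The space $\mathcal A^r$ consists of the real periodic functions with $\sum(1+|k|)^{2r}e^{4\pi|k|}|\hat y_k|^2<\infty$. The coordinates of $h$ are $h(0)$ and the mean-zero part of $\log h'$. Lemma 4 remains true (Appendix B).

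(iv) In Proposition 6 we truncate the Fourier series of $u_e-\mathrm{id}$, $h_v-\mathrm{id}$ and $Y^i_t\circ h_v$. The unknowns are $\mathrm{id}+p_e$, with $p_e$ a trigonometric polynomial of degree at most $\nu$. In the compositions, each factor $e^{2\pi ikp_e}$, $|k|\le\nu$, is replaced by the Taylor polynomial of the exponential of degree $\lceil C_2L\rceil$. At the truncation of an exact solution, $p_e$ is bounded in $C^4$. For large $C_2$, the replacement therefore changes (3.5) and its first derivative in $w$ by at most $e^{-3L}$ in $C^3$ at that point. We again have $n,d=O(L)$ and $n'=O(L^2)$, and Bernstein's inequality replaces Markov's.

Suppose now that $\Phi$ is bijective on rational homology through degree $6$. The labelled simplices form the pullback of the standard simplicial path fibration over $K(\mathbb R,2)\times K(\mathbb R,3)$, so they form the homotopy fibre of $\Phi$. The base is simply connected. By the Serre spectral sequence, the rational homology of the fibre vanishes in degrees $1,\dots,5$.

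We can thus construct a Borel contraction $S$, as in (4.2), within the fibre itself in degrees at most $4$. The $5$-cycle $Q_\omega-S\partial Q_\omega$ bounds there. Projecting to the nerve of $G$ contradicts Proposition 7, with $A_i$ the projection of $S(\partial_iQ_\omega)$ and $Z=0$. This proves:

**Theorem 10.** *The map $\Phi_*:H_k(\widetilde{\mathrm{Diff}}{}^\omega_+(S^1);\mathbb Q)\to H_k(K(\mathbb R,2)\times K(\mathbb R,3);\mathbb Q)$ is not bijective for some $k\le6$.*

The homomorphism for $\mathrm{Diff}^\omega_+(S^1)$ considered in [8] is obtained from $\Phi$ by the Borel construction for the circle action. By the Gysin sequence and the five lemma, it is not an isomorphism either.

## Appendix A – The monoid of charts

We use the following theorem of Moerdijk [12], which extends a result of Segal [17]. Suppose the object space of an étale groupoid has a basis of contractible open sets. Then its classifying space is weakly equivalent to that of the discrete category whose objects are these open sets and whose arrows are the sections of the groupoid carrying one into another.

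For $\overline\Gamma_1^\omega$, take the bounded open intervals. They are all isomorphic, so the category is equivalent to the monoid $\mathcal E$ of increasing analytic embeddings of $J=(-1,1)$ into itself.

It remains to show that the restriction $M\to\mathcal E$ is an equivalence on nerves. Its comma category is the set $\mathcal E$, ordered by $f\le f'$ when $f=f'\circ u$ for some $u\in M$. Let $\mathcal P$ consist of those $f$ that extend to a chart with $f(I)\subset J$. Then $f<f'$ holds exactly when $f\in\mathcal P$ and $f(I)\subset f'(J)$.

Thus $\mathcal P$ is directed. Every element outside $\mathcal P$ is maximal, and the elements strictly below it form a nonempty directed set. The nerve of the comma category is obtained from the contractible nerve of $\mathcal P$ by attaching cones along contractible subcomplexes. It is therefore contractible, and Quillen's Theorem A applies.

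## Appendix B – Ramer's formula

Let $O\subset\mathcal B$ be open and let $K:O\to\mathcal H$ be of class $C^1$. The restriction of $DK$ to $\mathcal H$ is then Hilbert–Schmidt. Assume that $1+K$ is a homeomorphism onto an open set, and that $1+DK$ is everywhere invertible on $\mathcal H$. Ramer's theorem [16] states that, for Borel $\mathcal N\subset O$,
$$\mu\big((1+K)\mathcal N\big)=\int_{\mathcal N}\rho_K\,d\mu,\qquad \rho_K=|\det\nolimits_2(1+DK)|\,\exp\!\big(-\operatorname{div}K-\tfrac12|K|_{\mathcal H}^2\big).$$
Here $\det_2$ is the Carleman–Fredholm determinant and $\operatorname{div}$ is the Gaussian divergence. The latter is a local operator, and for globally defined $K$ it satisfies
$$\int|\operatorname{div}K|^2\,d\mu\le\int\big(|K|^2_{\mathcal H}+\|DK\|_{HS}^2\big)\,d\mu .\tag{B.1}$$

*Proof of Lemma 4.* Put $f=g^{-1}$ and write $(T^i_g)^{-1}=1+K$. The only infinite-dimensional components of $K$ are the maps
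$$\omega\longmapsto\log f'\circ h_v .$$
The spaces $\mathcal A^1$ and $\mathcal A^2$ are Banach algebras, and integration maps $\mathcal A^1$ boundedly into $\mathcal A^2$. So $h_v\in\mathcal A^2$ is an analytic function of $\omega$, bounded together with its derivative on $U$.

Take representatives with $\theta\in\{0,\frac12\}$. If $U$ is small, the resolvents $(\zeta-h_v)^{-1}$, $|\zeta|=20$, are uniformly bounded in the complexification of $\mathcal A^2$. Cauchy's formula gives
$$\log f'\circ h_v=\frac1{2\pi i}\oint_{|\zeta|=20}\log f'(\zeta)\,(\zeta-h_v)^{-1}\,d\zeta .$$
Hence these components tend to $0$ in $C^1(U;\mathcal A^2)$ as $g\to\mathrm{id}$. In the periodic case the same conclusion follows from the series $\sum_k(\log f')^{(k)}(h_v-\mathrm{id})^k/k!$. The finite-dimensional components also tend to $0$ in $C^1$, by their defining formulas.

Thus $K\to0$ in $C^1(U;\mathcal H)$. In particular $(1+K)U_0\subset U$ eventually, and Ramer's theorem applies. Multiply $K$ by a smooth cutoff which equals $1$ on $U_0$ and is supported in $U$. Then (B.1) shows that $\operatorname{div}K\to0$ in $L^2(U_0)$. Consequently $\rho_K\to1$ in measure on $U_0$, and
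$$\mu(\mathcal N)\le2\int_{\mathcal N}\rho_K\,d\mu+\mu\big(U_0\cap\{\rho_K<\tfrac12\}\big)=2\,\mu\big((T^i_g)^{-1}\mathcal N\big)+o(1).\qquad∎$$
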